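\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ep}{\varepsilon}

\title{Sharp Bounds for Improper Intersections on Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
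\maketitle

\begin{abstract}
Let $X,Y$ be subvarieties of a simple complex abelian variety of dimension $g$, with $\dim X+\dim Y\ge g$. Baldi and Urbanik proved that $X$ and $[n]Y$ meet properly for all but finitely many $n$. How large does $n$ have to be?

We show that $n^2>c(g)(\deg X)^{g-1}\deg Y$ suffices, for all translates of $[n]Y$ at once, and that neither exponent can be lowered. We also bound the number of exceptional endomorphisms, and prove that in complementary dimension the intersection points equidistribute along every infinite sequence of endomorphisms. On an arbitrary abelian variety we determine the largest dimension of $X\cap([n]Y+t)$ for large $n$. The bounds come from a form of the geometric Zilber--Pink theorem for abelian varieties which is optimal up to constants depending on the dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

We work over $\C$, and subvarieties are closed and irreducible. Two subvarieties $X,Y$ of an abelian variety $A$ of dimension $g$ \emph{meet properly} if all components of $X\cap Y$ have dimension $\dim X+\dim Y-g$. This paper measures how often this fails when $Y$ is moved by endomorphisms of $A$.

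\begin{defn}\label{exc}
Suppose that $A$ is simple. A non-zero $\lambda\in\End(A)$ is \emph{exceptional} for $(X,Y)$ if there is a point $t\in A$ with
\[
\dim\bigl(X\cap(\lambda Y+t)\bigr)>\max(0,\dim X+\dim Y-g).
\]
\end{defn}

In the \emph{B\'ezout range} $\dim X+\dim Y\ge g$, a non-zero $\lambda$ is thus non-exceptional exactly when $X$ meets every translate of $\lambda Y$ properly.

\subsection{Motivations: moving by endomorphisms}

In the B\'ezout range, any two subvarieties of a simple abelian variety meet, by a theorem of Barth \cite{Barth}. Baldi and Urbanik added the following moving lemma.

\begin{thm}[{\cite[Thms.~1.6 and 1.8]{BU}}]\label{BUthm}
Let $(A,L)$ be a simple polarized abelian variety of dimension $g$, and let $X,Y$ be positive-dimensional subvarieties with $\dim X+\dim Y\ge g$.
\begin{enumerate}
\item[(1)] The number of $\lambda\in\End(A)$ for which $X$ and $\lambda Y$ do not meet properly is bounded in terms of $\deg_LX$, $\deg_LY$, $\chi(L)$ and $g$.
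\item[(2)] As $n$ runs through any infinite set of integers, the components of $X\cap[n]Y$ of the expected dimension are analytically dense in $X$.
\end{enumerate}
\end{thm}

The bound in (1) is not explicit. It is deduced from a uniform version of the geometric Zilber--Pink theorem, whose abelian case goes back to R\'emond \cite{Rem} and Habegger--Pila \cite[Prop.~6.1]{HP}. When $X$ and $Y$ are curves, Barroero, Dill and K\"uhne \cite[\S2]{BDK} show that at most two integers are exceptional. In higher dimension there can be arbitrarily many (Proposition~\ref{sharp}), so one asks how their size and number grow with $X$ and $Y$.

\subsection{Main results}

The results concern, in turn,
\begin{itemize}
\item[-] the size and number of exceptional endomorphisms (Theorem~\ref{main});
\item[-] the distribution of the intersection points (Theorem~\ref{equi});
\item[-] abelian varieties which are not simple (Theorem~\ref{nonsimple}); and
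\item[-] the geometric Zilber--Pink theorem itself (Theorem~\ref{structure}).
\end{itemize}
A closed set is \emph{cut out by} a line bundle $N$ if it is the set of common zeros of some global sections of $N$. A subvariety is \emph{isolated by} $N$ if it is an irreducible component of such a set. Unless stated otherwise, constants implied by $\ll$ are effective and depend only on $g$.

\subsubsection{Exceptional endomorphisms}

\begin{thm}\label{main}
Let $A$ be a simple abelian variety of dimension $g$, let $X,Y\subset A$ be subvarieties, and take degrees with respect to any ample line bundle $L$.
\begin{enumerate}
\item[(1)] If $X$ and $Y$ are cut out by ample line bundles $P$ and $Q$ respectively, then every exceptional integer $n$ satisfies
\[
n^2\ll (P^{g-1}\cdot Q).
\]
\item[(2)] Every exceptional integer $n$ satisfies
\[
n^2\ll(\deg X)^{g-1}\deg Y.
\]
\item[(3)] Summing over all exceptional $\lambda\in\End(A)$, we have
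\[
\sum_\lambda(\deg\lambda)^{1/g}\ll(\deg X)^{g-1}(\deg Y)^g.
\]
In particular, there are $\ll(\deg X)^{g-1}(\deg Y)^g$ exceptional endomorphisms, and $\ll(\deg X)^{(g-1)/3}(\deg Y)^{g/3}$ exceptional integers.
\end{enumerate}
\end{thm}

These bounds do not involve $\chi(L)$. They are attained on every simple abelian variety, already with $t=0$.

\begin{prop}\label{sharp}
Let $A$ be simple of dimension $g\ge2$, let $L$ be symmetric and very ample, and let implied constants depend on $(A,L)$.
\begin{enumerate}
\item[(1)] For all integers $u,v\ge1$ there are an irreducible divisor $X$ and an irreducible curve $Y$, cut out by $P=\cO(X)$ and $Q=L^{v^2}$, with $[uv]Y\subset X$ and $(P^{g-1}\cdot Q)\ll(uv)^2$.
\item[(2)] Neither exponent in Theorem~\ref{main}(2) can be lowered, even if the other subvariety is fixed.
\item[(3)] If $g\ge3$, there are a curve $Y$ and irreducible divisors $X$ of arbitrarily large degree which contain $[n]Y$ for $\gg(\deg X)^{(g-1)/3}$ integers $n$.
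\end{enumerate}
\end{prop}

\subsubsection{Equidistribution}

For $\lambda\in\End(A)$ put
\[
\varphi_\lambda:A\times A\to A,\qquad (y,x)\mapsto x-\lambda y.
\]
If $\lambda$ is an isogeny, the fibre of $\varphi_\lambda|_{Y\times X}$ over $t$ maps finitely onto $X\cap(\lambda Y+t)$. Suppose that $A$ is simple, $\dim X+\dim Y=g$, and $\lambda\neq0$ is not exceptional. Then $\varphi_\lambda:Y\times X\to A$ is finite and surjective, say of degree $d_\lambda$. Pulling back the Haar probability form $dt$ gives a probability measure $\nu_\lambda=d_\lambda^{-1}\varphi_\lambda^*dt$ on $Y\times X$. For an integer $n$ the Jacobian of $\varphi_n$ is a constant multiple of that of $\varphi_1$, so $\nu_n$ does not depend on $n$.

\begin{thm}\label{equi}
Let $A$ be simple and let $X,Y$ be positive-dimensional with $\dim X+\dim Y=g$. For every continuous function $f$ on $Y\times X$,
\[
\sup_{t\in A}\ \Bigl|\frac1{d_\lambda}\sum_{\substack{(y,x)\in Y\times X\\ x=\lambda y+t}}f(y,x)-\int f\,d\nu_\lambda\Bigr|\longrightarrow0
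\]
as $\lambda$ leaves every finite subset of $\End(A)$. Points are counted without multiplicity. Every weak limit of the $\nu_\lambda$ has support $Y\times X$.
\end{thm}

\begin{cor}\label{dense}
Let $A$ be simple and let $X,Y$ be positive-dimensional with $\dim X+\dim Y\ge g$. A non-empty analytically open subset of $X$ meets every translate of $\lambda Y$, for all but finitely many $\lambda\in\End(A)$.
\end{cor}

This extends Theorem~\ref{BUthm}(2) to all endomorphisms, including units, which contract some directions.

\subsubsection{Arbitrary abelian varieties}

For an abelian subvariety $B\subset A$, let $f_B(X)$ be the largest dimension of the intersection of $X$ with a coset of $B$. Set
\[
e(X,Y)=\max_B\bigl(f_B(X)+f_B(Y)-\dim B\bigr).
\]
For simple $A$ this is $\max(0,\dim X+\dim Y-g)$.

\begin{thm}\label{nonsimple}
Let $A$ be any abelian variety of dimension $g$, let $L$ be ample, and let $X,Y\subset A$ be subvarieties. For every integer $n\ne0$,
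\[
\max_{t\in A}\ \dim\bigl(X\cap([n]Y+t)\bigr)\ge e(X,Y).
\]
The integers $n$ for which the inequality is strict satisfy
\[
\sum n^2\ll\chi(L)^2(\deg X\deg Y)^g.
\]
\end{thm}

So in the B\'ezout range, $X$ meets all translates of $[n]Y$ properly for large $n$ if and only if $e(X,Y)=\dim X+\dim Y-g$.

\subsubsection{Uniformity}

For a subvariety $W$ of an abelian variety, let $B_W$ be the abelian subvariety generated by $W-W$, and let $\df W=\dim B_W-\dim W$ be the \emph{defect}.

\begin{defn}
A subvariety $W$ of a closed set $V$ is \emph{weakly optimal} in $V$ (geodesic-optimal in \cite{HP}) if $\df W'>\df W$ for all subvarieties $W'$ with $W\subsetneq W'\subset V$.
\end{defn}

The geometric Zilber--Pink theorem says that only finitely many $B_W$ occur for weakly optimal $W$. Effective results in this direction are known for tori \cite{BMZ}, and polynomial degree bounds are known for Shimura varieties \cite{BiD}. For abelian varieties we prove the following.

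\begin{thm}\label{structure}
Let $G$ be an abelian variety of dimension $g$, and let $V\subset G$ be a closed set cut out by an ample line bundle $N$.
\begin{enumerate}
\item[(1)] Every weakly optimal subvariety of $V$ is isolated by $N^c$, where $c=6(8g^2)^g$.
\item[(2)] If $W_1,\dots,W_k$ are weakly optimal in $V$ and the $B_{W_i}$ are pairwise distinct, then
\[
\sum_{i=1}^k\deg_NW_i\ll(N^g).
\]
\end{enumerate}
\end{thm}

A smooth complete intersection of members of $|N|$ of positive dimension is weakly optimal in itself and has degree $(N^g)$. So only the constants can be improved.

\begin{rem}
We do not know the best exponent of $\deg Y$ in Theorem~\ref{main}(3), and we do not claim that the bound in Theorem~\ref{nonsimple} is sharp.

Outside the B\'ezout range our results control the positive-dimensional components of $X\cap[n]Y$, but not its isolated points. For those, the density-one statement \cite[Thm.~1.11]{BU} has been improved to a finiteness statement for curves in \cite{BDK}. Finiteness in general follows from the proof of the abelian Zilber--Pink conjecture announced in \cite{OAI}, together with \cite{BaD}. We use none of these works, and we do not obtain a version of that finiteness which is uniform in $A$.
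\end{rem}

\subsection{Plan of the paper}

Section~\ref{sec:back} collects background on multiplier ideals and degrees. Section~\ref{sec:bounds} deduces Theorem~\ref{main}, Proposition~\ref{sharp} and Theorem~\ref{nonsimple} from Theorem~\ref{structure}.

Section~\ref{sec:unif} proves Theorem~\ref{structure}. As in Bombieri--Masser--Zannier \cite{BMZ}, we descend through loci where a Jacobian drops rank. Multiplier ideals ensure that each step multiplies the degree of the equations by a constant only. When the descent stops, a geometric form of the argument of Ax \cite{Ax} identifies the variety that has been reached.

Section~\ref{sec:equi} proves Theorem~\ref{equi} by Fourier analysis.

\section{General background}\label{sec:back}

\subsection{Abelian subvarieties}

We identify all tangent spaces of an abelian variety $G$ with $\Lie G$. For a subvariety $W$ and large $k$, the sum map sends $W^k$ onto a coset of $B_W$. By generic smoothness, $\Lie B_W$ is therefore spanned by the spaces $T_pW$, for $p$ in any dense open subset of the smooth locus. Recall also that $G$ has only countably many abelian subvarieties, that effective divisors on $G$ are nef, and that the cube of an ample line bundle on $G$ is very ample.

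\subsection{Multiplier ideals}

In this subsection $M$ is a smooth projective variety of dimension $d\ge1$ with $-K_M$ nef, and $H$ is very ample on $M$. The next lemma is the tie-breaking method of Kawamata and Shokurov. For the vanishing theorems see \cite[Ch.~9]{Laz}.

\begin{lem}\label{chain}
Let $\mathfrak a\ne0$ be an ideal sheaf generated by sections of $H^m$, with zero set $S$. There are subvarieties $Z_1,\dots,Z_r$ with union $S$, and ideal sheaves $J_0=\cO_M,J_1,\dots,J_r$, such that:
\begin{enumerate}
\item[(a)] the zero set of $J_i$ is $Z_1\cup\dots\cup Z_i$, and $J_i$ is the ideal of $Z_i$ away from $Z_1\cup\dots\cup Z_{i-1}$;
\item[(b)] $H^j(M,J_i\otimes H^k)=0$ for $j>0$ and $k>dm$;
\item[(c)] $J_i\otimes H^k$ is globally generated for $k>d(m+1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a log resolution $\pi:\widetilde M\to M$ of $\mathfrak a$ by blow-ups with smooth centres over $S$. Write $\mathfrak a\cO_{\widetilde M}=\cO(-\sum a_iE_i)$ with $a_i>0$, and $K_{\widetilde M/M}=\sum k_iE_i$. Choose rationals $\ep_i\in(0,1)$ such that $\pi^*H-\sum\ep_iE_i$ is ample. Since ampleness is an open condition, we may assume that the numbers $s_i=(k_i+1-\ep_i)/a_i$ are distinct. Order them increasingly, put $s_0=0$, and let $r$ be the last index with $s_r\le d$. Define $Z_i=\pi(E_i)$ and
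\[
J_i=\pi_*\cO\Bigl(\sum_l\bigl(k_l-\lfloor s_ia_l+\ep_l\rfloor\bigr)E_l\Bigr)\subset\cO_M.
\]
The coefficient of $E_l$ is negative exactly when $l\le i$, and it equals $-1$ for $l=i$. This gives (a). At the generic point of a component of $S$, the log canonical threshold of $\mathfrak a$ is at most the codimension of that component, hence at most $d$. So the component is contained in some $Z_i$ with $i\le r$.

For $k>dm$ the $\mathbb Q$-divisor
\[
\pi^*\bigl((k-1-s_im)H-K_M\bigr)+s_i\Bigl(m\pi^*H-\sum a_lE_l\Bigr)+\Bigl(\pi^*H-\sum\ep_lE_l\Bigr)
\]
is a sum of two nef divisors and an ample one. Its round-up plus $K_{\widetilde M}$ is $k\pi^*H$ plus the divisor defining $J_i$. Kawamata--Viehweg vanishing, in its absolute and relative forms, gives (b). Castelnuovo--Mumford regularity then gives (c).
\end{proof}

\subsection{Degrees}

Given a very ample $N$ on an abelian variety $G$ and a subvariety $Z$, let $h_Z(k)$ be the rank of the restriction $H^0(G,N^k)\to H^0(Z,N^k)$. In projective space, the following estimate is due to Chardin and Philippon \cite{CP}.

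\begin{lem}\label{hilb}
Let $g=\dim G$, and let $Z$ be a subvariety of dimension $r$ isolated by $N^m$. Then
\[
h_Z(gm+1+j)\ge\binom{j+r}{r}\deg_NZ\qquad(j\ge0).
\]
\end{lem}

\begin{proof}
We may assume $r\ge1$. General sections $\ell_0,\dots,\ell_r$ of $N$ define a finite map $Z\to\mathbb P^r$ of degree $D=\deg_NZ$. Its fibre over $(1:0:\dots:0)$ consists of $D$ distinct points. These are isolated zeros of the ideal generated by $\ell_1,\dots,\ell_r$ and the sections of $N^m$ vanishing on $Z$. Lemma~\ref{chain}(b), applied to the last ideal of the chain, gives sections $\sigma_1,\dots,\sigma_D$ of $N^{gm+1}$ whose matrix of values at these points is invertible. The same then holds on nearby fibres. So a relation $\sum\sigma_iF_i(\ell_0,\dots,\ell_r)=0$ on $Z$, with forms $F_i$ of degree $j$, forces all $F_i$ to vanish.
\end{proof}

\begin{lem}\label{mindeg}
Let $A$ be simple of dimension $g$. For every ample $L$ and every curve $C\subset A$ we have $(L\cdot C)\ge g^{-2}(L^g)^{1/g}$.
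\end{lem}

\begin{proof}
A strict subvariety of $A$ has finite stabilizer, so adding $C$ to it raises its dimension. Hence the sum map $s:C^g\to A$ is surjective. By Cauchy--Schwarz, $g\sum\pr_i^*L-s^*L$ is nef. Therefore $(L^g)\le g^g\,g!\,(L\cdot C)^g$.
\end{proof}

\begin{lem}\label{interp}
Let $A$ be simple of dimension $g$, let $L$ be very ample, and put $\ell=(L^g)^{1/g}$. A subvariety $X$ of dimension $a\ge1$ lies in a closed set of dimension $a$ cut out by $L^\delta$, for some integer $1\le\delta\ll(\deg X)/\ell$.
\end{lem}

\begin{proof}
Cutting by hyperplanes and using Lemma~\ref{mindeg}, we see that positive-dimensional subvarieties have degree at least $\ell/g^2$. In particular $\rho=g^2(\deg X)/\ell$ is at least $1$. Let $S(m)$ be the zero set of all sections of $L^m$ vanishing on $X$. It decreases with $m$.

Let $Z$ be a component of $S(m)$ with $\dim Z>a$, and let $k\ge2(gm+1)$. By Lemma~\ref{hilb},
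\[
h_Z(k)\ge\frac{\ell\,k^{a+1}}{g^2\,2^g\,g!}.
\]
The degree of a projective variety exceeds its codimension in its linear span. Applying this to the embedding by $L^k$ gives
\[
h_X(k)\le k^a\deg X+a\le(g+1)k^a\deg X.
\]
If also $k>2^g(g+1)!\,\rho$, then $h_Z(k)>h_X(k)$, so some section of $L^k$ vanishes on $X$ but not on $Z$. Thus $\dim S(k)<\dim S(m)$ for some $k\ll m+\rho$, unless $\dim S(m)=a$ already. Start from $m=1$ and repeat at most $g$ times.
\end{proof}

\section{Intersections of subvarieties: size and number of exceptions}\label{sec:bounds}

Throughout this section we assume Theorem~\ref{structure}. We write $a=\dim X$ and $b=\dim Y$. Replacing $L,P,Q$ by their cubes only changes constants, so we take them very ample.

\subsection{Proof of Theorem~\ref{main}}

There are no exceptional endomorphisms if $a=0$ or $b=0$, so assume $a,b\ge1$. Let $X'\supset X$ and $Y'\supset Y$ be closed sets of dimensions $a$ and $b$, cut out by $P$ and $Q$. For part (1) take $X'=X$ and $Y'=Y$. For parts (2) and (3) use Lemma~\ref{interp}, so that
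\begin{equation}\label{deltas}
P=L^{\delta_X},\quad Q=L^{\delta_Y},\qquad \delta_X\ll(\deg X)/\ell,\quad\delta_Y\ll(\deg Y)/\ell.
\end{equation}
The set $V=Y'\times X'\subset A\times A$ is cut out by $N=Q\boxtimes P$. Let $\Gamma_\lambda=\ker\varphi_\lambda$ be the graph of $\lambda$.

\begin{lem}\label{optimal}
If $\lambda$ is exceptional, then $V$ has a weakly optimal subvariety $W_\lambda$ of positive dimension with $B_{W_\lambda}=\Gamma_\lambda$.
\end{lem}

\begin{proof}
Some coset of $\Gamma_\lambda$ meets $V$ in a component $W$ of dimension $w>\max(0,a+b-g)$. Since $\Gamma_\lambda\cong A$ is simple, $B_W=\Gamma_\lambda$. If $W\subsetneq W'\subset V$, then $W'$ is not contained in the coset. Since $(A\times A)/\Gamma_\lambda\cong A$ is simple too, $B_{W'}=A\times A$. Hence
\[
\df W'\ge2g-a-b>g-w=\df W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1) and (2)]
Let $n$ be exceptional, and put $W=W_n$ and $w=\dim W$. Then $W$ is the graph of $y\mapsto ny+t$ over $W'=\pr_1W$, for some $t$. By Theorem~\ref{structure}(1), $W$ is isolated by $N^c$ with $c\ll1$. So there is a chain of subvarieties
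\[
W'\times A=R_0\supset R_1\supset\dots\supset R_g=W
\]
in which $R_{i+1}$ is a component of the divisor of a section of $N^c$ on $R_i$. Write $Q_i=\pr_i^*Q$. As $N$, $Q_1$ and $Q_2$ are nef,
\[
(W\cdot Q_1^{w-1}\cdot Q_2)\le c^g\,(R_0\cdot N^g\cdot Q_1^{w-1}\cdot Q_2)=g\,c^g\,(W'\cdot Q^w)\,(P^{g-1}\cdot Q).
\]
The left side equals $n^2(W'\cdot Q^w)$, because $[n]^*Q$ is numerically equivalent to $n^2Q$. Dividing by $(W'\cdot Q^w)$ gives $n^2\le gc^g(P^{g-1}\cdot Q)$, which is (1). With the choice \eqref{deltas},
\[
(P^{g-1}\cdot Q)=\delta_X^{g-1}\delta_Y\ell^g\ll(\deg X)^{g-1}\deg Y,
\]
which is (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Cutting $W_\lambda$ by general members of $|N|$ gives a curve $C$ with $(N\cdot C)\le\deg_NW_\lambda$. The line bundle $\lambda^*L$ is ample, with top self-intersection $(\deg\lambda)\ell^g$. By Lemma~\ref{mindeg},
\[
\deg_NW_\lambda\ge\delta_X(\lambda^*L\cdot\pr_1C)\ge g^{-2}\,\delta_X\,\ell\,(\deg\lambda)^{1/g}.
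\]
The graphs $\Gamma_\lambda$ are pairwise distinct, so Theorem~\ref{structure}(2) yields
\[
\delta_X\,\ell\sum_\lambda(\deg\lambda)^{1/g}\ll(N^{2g})\ll\delta_X^g\delta_Y^g\ell^{2g}.
\]
Now apply \eqref{deltas}. For the last assertion, note that $(\deg[n])^{1/g}=n^2$, and that the squares of $k$ distinct non-zero integers add up to $\gg k^3$.
\end{proof}

\subsection{Proof of Proposition~\ref{sharp}}

Here implied constants depend on $(A,L)$. Fix a smooth curve $C$ which is a complete intersection of $g-1$ members of $|L|$. We have $h^0(A,L^k)=k^g\chi(L)$ and $h^0(C,[u]^*L^k)\le ku^2\deg C+1$. So for every non-empty finite set $I$ of positive integers,
\begin{equation}\label{siegel}
\text{some member of $|L^k|$ contains }\bigcup_{u\in I}[u]C,\qquad\text{with } k^{g-1}\ll\sum_{u\in I}u^2.
\end{equation}

(1) Take $I=\{u\}$, and let $X$ be a component of this divisor containing $[u]C$. It is ample because $A$ is simple, and $kL-X$ is nef. Let $Y=[v]^{-1}C$. This curve is cut out by $L^{v^2}$. It is smooth, and connected because it is a complete intersection of ample divisors, so it is irreducible. Finally $[uv]Y=[u]C\subset X$, and $(P^{g-1}\cdot Q)\le k^{g-1}v^2(L^g)\ll(uv)^2$.

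(2) With $v=1$ and $u=n$ in (1), the curve $Y$ is fixed and $(\deg X)^{g-1}\ll n^2$. For the other exponent, take $X=C$ and $Y=[n]^{-1}D$, where $D\in|L|$ is a smooth divisor containing $C$. As before $Y$ is irreducible. We have $X\subset[n]Y$ and $\deg Y=n^2(L^g)$.

(3) Take $Y=C$ and $I=\{1,\dots,R\}$ in \eqref{siegel}, and let $X_j$ be the components of the divisor. Then $\sum\deg X_j\ll R^{3/(g-1)}$. Let $s_j$ be the sum of $u^2$ over those $u\in I$ with $[u]C\subset X_j$. Theorem~\ref{main}(3) gives $s_j\ll(\deg X_j)^{g-1}$. Therefore
\[
R^3\ll\sum_js_j\le\bigl(\max_js_j\bigr)^{\frac{g-2}{g-1}}\sum_js_j^{\frac1{g-1}}\ll\bigl(\max_js_j\bigr)^{\frac{g-2}{g-1}}R^{\frac3{g-1}}.
\]
As $g\ge3$, some $s_j$ is $\gg R^3$. The divisor $X_j$ then contains $\gg R$ of the curves $[u]C$, and $R^3\ll(\deg X_j)^{g-1}\ll R^3$.\qed

\subsection{Proof of Theorem~\ref{nonsimple}}

Put $e=e(X,Y)$ and $V=Y\times X$. For $n\ne0$, the maximum in the theorem is the largest dimension of a fibre of $\varphi_n|_V$. If subvarieties $X'\subset X$ and $Y'\subset Y$ lie in cosets of $B$, then $\varphi_n$ maps $Y'\times X'$ to a coset of $B$. It therefore has a fibre of dimension at least $\dim X'+\dim Y'-\dim B$. This proves the inequality. Call $n\ne0$ \emph{bad} if the inequality is strict.

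A projective variety of degree $D$ is the common zero set of forms of degree $D$. So $V$ is cut out by $N=L^{\deg Y}\boxtimes L^{\deg X}$. Let $\mathcal B$ be the set of the $B_Z$, for $Z$ weakly optimal in $V$. For $B\in\mathcal B$, choose such a $Z_B$ of largest dimension with $B_{Z_B}=B$, and put $r_B=\dim Z_B-e$. By Theorem~\ref{structure}(2), $\mathcal B$ is finite and
\begin{equation}\label{sumB}
\sum_{B\in\mathcal B}\deg_{L\boxtimes L}Z_B\le\sum_{B\in\mathcal B}\deg_NZ_B\ll\chi(L)^2(\deg X\deg Y)^g.
\end{equation}

\begin{lem}\label{drop}
If $n$ is bad, then $\dim\varphi_n(B)<r_B$ for some $B\in\mathcal B$. For a given $B\in\mathcal B$, this inequality holds for only finitely many $n$.
\end{lem}

\begin{proof}
Let $W$ be a component of a fibre of $\varphi_n|_V$ with $\dim W>e$. Among the subvarieties of $V$ containing $W$ and of defect at most $\df W$, choose $Z$ of largest dimension. It is weakly optimal. Put $B=B_Z$. Since $B_W\subset B\cap\ker\varphi_n$,
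\[
\dim\varphi_n(B)\le\dim B-\dim B_W\le\dim Z-\dim W<r_B.
\]

For the second claim we degenerate $B$ to a product; a similar degeneration appears in \cite{OAI}. Let $B_1=\pr_1B$, and let $B_2$ be the identity component of $\{x:(0,x)\in B\}$. The variety $\pr_1Z_B\subset Y$ lies in a coset of $B_1$. Each component of a fibre of $Z_B\to\pr_1Z_B$ is a subvariety of $X$ in a coset of $B_2$. With $B'=B_1+B_2$ we get $f_{B'}(X)+f_{B'}(Y)\ge\dim Z_B$, and hence $\dim B'\ge r_B$.

There is a linear map $\theta:\Lie B_1\to\Lie A$ such that $\Lie B$ consists of the pairs $(v,\theta v+v')$ with $v\in\Lie B_1$ and $v'\in\Lie B_2$. So $\dim\varphi_n(B)$ is the rank of $(v,v')\mapsto v-\theta v/n+v'$. For large $|n|$ this is at least the rank of the limit map, which is $\dim B'$.
\end{proof}

In particular some integer $m_0\ne0$ is not bad. For $B\in\mathcal B$ with $r_B\ge1$, consider
\[
p_B(m)=\bigl(Z_B\cdot(\varphi_m^*L)^{r_B}\cdot(L\boxtimes L)^e\bigr).
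\]
By the theorem of the cube, this is a polynomial in $m$ with integer coefficients, of degree at most $2r_B\le4g$. It vanishes at an integer $m$ exactly when $\dim\varphi_m(Z_B)<r_B$. Thus $p_B(m_0)\ne0$, while every bad $n$ is a root of some $p_B$.

For rational $m$, the class $\varphi_m^*L$ and the class $(1+m^2)(L\boxtimes L)-\varphi_m^*L$ are nef. Hence
\[
0\le p_B(m)\le(1+m^2)^{r_B}\deg_{L\boxtimes L}Z_B.
\]
By the upper bound and interpolation, the coefficients of $p_B$ are $\ll\deg_{L\boxtimes L}Z_B$ in absolute value. By the lower bound, all real roots are multiple. So if $n\ne0$ is an integer root, then $(m-n)^2$ divides $p_B$ in $\Z[m]$, and $n^2$ divides the lowest non-zero coefficient. Each $p_B$ has at most $2g$ such roots, and \eqref{sumB} finishes the proof.\qed

\section{Atypical intersections and uniformity}\label{sec:unif}

\subsection{The descent}

Let $M$, $H$ and $d$ be as in Lemma~\ref{chain}. Call a subbundle $E\subset T_M$ \emph{admissible} if $E\otimes H$ is globally generated, and assume that $T_M$ is admissible. For a subvariety $Z$, let $Z_E$ be the dense open set of smooth points $p$ at which $\dim(T_pZ\cap E_p)$ is minimal. Put $\kappa(d)=2(8d^2)^d$.

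\begin{prop}\label{descent}
Let $\Sigma$ be a non-empty finite set of subvarieties of $M$. There are a non-empty subset $\Sigma'\subset\Sigma$ and a subvariety $Z$ containing all members of $\Sigma'$ such that:
\begin{enumerate}
\item[(a)] some section of $H^{\kappa(d)}$ vanishes identically on the members of $\Sigma\setminus\Sigma'$ and on no member of $\Sigma'$;
\item[(b)] $Z$ is isolated by $H^{\kappa(d)}$, and every section of $H$ which vanishes on all members of $\Sigma$ vanishes on $Z$;
\item[(c)] for every admissible $E$, some member of $\Sigma'$ meets $Z_E$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $m_j=(8d^2)^j$. We construct non-empty sets $\Sigma_j$ and subvarieties $Z^{(j)}$ with the following property: the members of $\Sigma_j$ lie in $Z^{(j)}$, and at the generic point of each of them, the ideal of $Z^{(j)}$ is generated by the sections of $H^{m_j}$ vanishing on $Z^{(j)}$. Start with $\Sigma_0=\Sigma$ and $Z^{(0)}=M$.

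Suppose that some section $\sigma$ of $H^{6dm_j}$ vanishes on all members of $\Sigma_j$ but not on $Z^{(j)}$. Apply Lemma~\ref{chain} to the ideal $\mathfrak a$ generated by $\sigma$ and the sections of $H^{6dm_j}$ vanishing on $Z^{(j)}$. Let $i$ be least such that $Z_1\cup\dots\cup Z_i$ contains all members of $\Sigma_j$. Put $Z^{(j+1)}=Z_i$, and let $\Sigma_{j+1}$ consist of the members not contained in $Z_1\cup\dots\cup Z_{i-1}$.

Since $m_{j+1}>d(6dm_j+1)$, the sheaves $J_i\otimes H^{m_{j+1}}$ and $J_{i-1}\otimes H^{m_{j+1}}$ are globally generated. The first gives the required property for $j+1$. A general section $\tau_{j+1}$ of the second vanishes on the members of $\Sigma_j\setminus\Sigma_{j+1}$ and on no member of $\Sigma_{j+1}$. Near the generic point of a member of $\Sigma_{j+1}$, the zero set of $\mathfrak a$ is $Z^{(j)}\cap\{\sigma=0\}$. Hence $Z^{(j+1)}\subsetneq Z^{(j)}$.

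The process stops at some $j\le d$. Put $Z=Z^{(j)}$, $\Sigma'=\Sigma_j$ and $m=m_j$. The product of the $\tau$'s has degree at most $\kappa(d)$. Multiplying it by a power of a general section of $H$ gives (a). Because the process has stopped,
\begin{equation}\label{stop}
\text{a section of $H^k$, $k\le6dm$, which vanishes on all members of $\Sigma'$ vanishes on $Z$.}
\end{equation}
The sections of $H^m$ vanishing on $Z$ generate its ideal at its generic point. Together with \eqref{stop} this gives (b).

For (c), let $r$ be the generic rank of $E|_Z\to T_M|_Z/T_Z$. Choose sections $f_1,\dots,f_r$ of $H^m$ vanishing on $Z$, and sections $\partial_1,\dots,\partial_r$ of $E\otimes H$, such that $\det(\partial_if_l)\ne0$ at a general point of $Z$. Choose also a section $h$ of $H^m$ not vanishing on $Z$. In a local trivialization $h^2\partial_i(f_l/h)=h\,\partial_if_l-f_l\,\partial_ih$. So
\[
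D_E=\det\bigl(h^2\partial_i(f_l/h)\bigr)
\]
is a global section of $H^{r(2m+1)}$, equal to $h^r\det(\partial_if_l)$ along $Z$. At a point $p\in Z$ where $D_E\ne0$, the $df_l$ are independent on $E_p$. In particular $Z$ is smooth where $D_{T_M}\ne0$, and the points of $Z$ where $D_ED_{T_M}\ne0$ belong to $Z_E$. This product has degree at most $2d(2m+1)\le6dm$ and does not vanish on $Z$. By \eqref{stop} it does not vanish on some member of $\Sigma'$.
\end{proof}

\subsection{Proof of Theorem~\ref{structure}(1)}

Replace $N$ by $N^3$, so that it is very ample. A linear subspace $\Pi\subset\Lie G$ defines an admissible constant subbundle of $T_G$, which we also call $\Pi$. The next statement is Ax's theorem \cite{Ax}, with a bound on the equations.

\begin{prop}\label{ax}
Let $V\subset G$ be cut out by the very ample $N$. Let $U\subset V$ be a connected, locally closed complex submanifold of $G$ whose tangent spaces lie in a linear subspace $\Pi$. There is a subvariety $Z$ isolated by $N^{\kappa(g)}$ such that $U\subset Z\subset V$ and
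\[
\dim B_Z-\dim(\Pi\cap\Lie B_Z)\le\dim Z-\dim U.
\]
\end{prop}

\begin{proof}
The Zariski closure $\overline U$ is irreducible, and every non-empty open subset of $U$ is Zariski dense in it. Apply Proposition~\ref{descent} to $M=G$ and $\Sigma=\{\overline U\}$. By (b), $Z\subset V$. By (c), every non-empty open subset of $U$ meets $Z_\Theta$, for every subspace $\Theta\subset\Lie G$.

Take $p_0\in U\cap Z_\Pi$. Near $p_0$, a local inverse of the exponential defines a holomorphic map $q:Z\to(\Lie G)/\Pi$. It has constant rank
\[
r=\dim Z-\dim(T_{p_0}Z\cap\Pi)\le\dim Z-\dim U.
\]
After shrinking, $q$ is a submersion onto a submanifold, whose tangent space at $q(p)$ is $(T_pZ+\Pi)/\Pi$. But $q$ is constant on $U$ near $p_0$. So $T_pZ+\Pi$ is a fixed space $\Theta$ for all $p$ in an open subset of $U$.

One of these points lies in $Z_\Theta$, and there $T_pZ\subset\Theta$. By the definition of $Z_\Theta$, all tangent spaces of $Z$ at smooth points then lie in $\Theta$. Hence $\Lie B_Z\subset\Theta$, and the left side of the inequality is at most $\dim\Theta-\dim\Pi=r$.
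\end{proof}

Now let $W$ be weakly optimal in $V$. Apply Proposition~\ref{ax} to the smooth locus of $W$, with $\Pi=\Lie B_W$. Since $B_W\subset B_Z$, the inequality reads $\df Z\le\df W$. So $Z=W$, and $W$ is isolated by $N^{\kappa(g)}$.\qed

\subsection{Proof of Theorem~\ref{structure}(2)}

We keep $N$ very ample, and may assume that all $B_{W_i}$ have the same dimension $\beta$. Let $\Gr$ be the Grassmannian of $\beta$-planes in $\Lie G$. Put
\[
M=G\times\Gr,\qquad H=N\boxtimes\cO(1),\qquad\kappa=\kappa(\dim M)\ll1.
\]
The bundle $T_M$ is globally generated. So is the twist by $\cO(1)$ of the tautological bundle on $\Gr$. Thus the subbundle $E\subset T_M$ with fibre $\Pi\oplus0$ at $(p,\Pi)$ is admissible. Write $\widehat W_i=W_i\times\{\Lie B_{W_i}\}$.

\begin{lem}\label{single}
Let $\Sigma$ be a non-empty set of some of the $\widehat W_i$. Then some section of $H^\kappa$ vanishes on all members of $\Sigma$ except exactly one.
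\end{lem}

\begin{proof}
Let $\Sigma'$ and $Z$ be given by Proposition~\ref{descent}. By (b), $Z\subset V\times\Gr$. It suffices to show that $Z$ lies over a single point of $\Gr$, for then $\Sigma'$ has one element and (a) applies.

On $Z_E$, the spaces $TZ\cap E$ form a bundle $F$, say of rank $w$. Locally $F$ is the kernel of the differential of $(p,\Pi)\mapsto(\log p\bmod\Pi,\ \Pi)$, so it is tangent to a foliation. A local leaf through $(p,\Pi)$ has the form $U\times\{\Pi\}$, where $U\subset V$ has dimension $w$ and is tangent to $\Pi$. Proposition~\ref{ax}, applied to $U$, gives an abelian subvariety $B$ and an integer $s\le\beta$ with
\begin{equation}\label{three}
F_{(p,\Pi)}\subset\Lie B,\qquad\dim(\Pi\cap\Lie B)\ge s,\qquad\dim_p\bigl(V\cap(p+B)\bigr)\ge w+\dim B-s.
\end{equation}
For fixed $(B,s)$ these conditions are Zariski closed on $Z_E$; for the last one, use the semicontinuity of the fibre dimension of $V\to G/B$. There are countably many pairs $(B,s)$, and $Z_E$ is an irreducible complex variety. So one pair satisfies \eqref{three} on all of $Z_E$.

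By (c), some member $\widehat W$ of $\Sigma'$ meets $Z_E$. Its tangent space at a general point lies in $F$. Hence $w\ge\dim W$, and the first condition gives $B_W\subset B$. Apply the third condition at a general point of $W$. It yields a component $W'\supset W$ of $V\cap(W+B)$ with
\[
\dim W'\ge\dim W+\dim B-s.
\]
Then $\df W'\le s-\dim W\le\df W$. Weak optimality forces $W'=W$, and so $\dim B\le s$. The second condition now says that $\Lie B\subset\Pi$ at every point of $Z_E$. Since $\dim B\ge\dim B_W=\beta$, we get $\Pi=\Lie B$ throughout.
\end{proof}

Apply the lemma repeatedly, removing the distinguished member each time. After renumbering, we obtain sections $\tau_1,\dots,\tau_k$ of $H^\kappa$ such that $\tau_i$ does not vanish on $\widehat W_i$, but vanishes on $\widehat W_j$ for all $j>i$.

Put $m=g\kappa(g)+1$. By part (1) and Lemma~\ref{hilb}, there is a subspace $R_i\subset H^0(M,H^m)$ of dimension $\deg_NW_i$ which restricts injectively to $\widehat W_i$. The subspaces $\tau_iR_i$ of $H^0(M,H^{\kappa+m})$ are independent. Indeed, given a relation $\sum\tau_ir_i=0$, take the largest $i$ with $r_i\ne0$ and restrict to $\widehat W_i$ to get a contradiction. Therefore
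\[
\sum_i\deg_NW_i\le h^0(M,H^{\kappa+m})=\frac{(\kappa+m)^g(N^g)}{g!}\,h^0\bigl(\Gr,\cO(\kappa+m)\bigr)\ll(N^g).
\]
This completes the proof of Theorem~\ref{structure}.\qed

\section{Intersections of subvarieties: equidistribution}\label{sec:equi}

In this section $A$ is simple, and $a=\dim X\ge1$ and $b=\dim Y\ge1$ satisfy $a+b=g$. Constants may depend on $A,X,Y$. Fix a Hermitian metric on $\Lie A$ for which $A$ has volume $1$, and write $\lambda^*$ for the adjoint of $\lambda$. Integrals over subvarieties are taken over the smooth locus, against the induced volume.

\subsection{The Jacobian}

Let $\tau_y\in\bigwedge^b\Lie A$ and $\tau_x\in\bigwedge^a\Lie A$ be unit vectors representing $T_yY$ and $T_xX$. Let $\sigma_1\ge\dots\ge\sigma_g>0$ be the singular values of $\lambda\ne0$ on $\Lie A$. Then $\Delta_\lambda=\sigma_1\cdots\sigma_b$ is the operator norm of $\lambda$ on $\bigwedge^b\Lie A$. Put
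\[
j_\lambda(y,x)=\Delta_\lambda^{-1}\,|\lambda\tau_y\wedge\tau_x|\le1.
\]
On $Y\times X$ we have $\varphi_\lambda^*dt=\Delta_\lambda^2\,j_\lambda^2\,d\mathrm{vol}$.

\begin{lem}\label{jac}
The integral $\int_{Y\times X}j_\lambda^2$ is bounded below by a positive constant independent of $\lambda$.
\end{lem}

\begin{proof}
Let $Z$ be $X$ or $Y$, and let $\Pi$ be a subspace of dimension $g-\dim Z$. We claim that $T_pZ\cap\Pi=0$ for general $p$. Otherwise $TZ\cap\Pi$ is tangent to a foliation of $Z_\Pi$ with leaves $U$ of positive dimension. Proposition~\ref{ax} gives $U\subset Z'\subset Z$, and $B_{Z'}=A$ by simplicity. Its inequality becomes $\dim Z\le\dim Z'-\dim U$, which is absurd.

By the claim and the compactness of the Grassmannian, there is $c>0$ such that
\[
\int_X|\theta\wedge\tau_x|^2\ge c|\theta|^2\quad\text{and}\quad\int_Y|\langle\tau_y,\theta\rangle|^2\ge c|\theta|^2
\]
for all decomposable $\theta\in\bigwedge^b\Lie A$. Let $e_i$ be an orthonormal basis with $\lambda^*\lambda e_i=\sigma_i^2e_i$. Then $|\lambda\tau_y|\ge\Delta_\lambda|\langle\tau_y,e_1\wedge\dots\wedge e_b\rangle|$. Integrating first over $X$ and then over $Y$ gives $\int j_\lambda^2\ge c^2$.
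\end{proof}

Let $\Lambda^\vee\subset\Lie A$ be the dual of the period lattice with respect to $\operatorname{Re}\langle\,,\rangle$, and let $\chi_\xi$ be the character of $A$ attached to $\xi\in\Lambda^\vee$. We have $\chi_\xi\circ\lambda=\chi_{\lambda^*\xi}$. The next lemma provides a shape at which the point $t$ can be smeared out, adapted to $\lambda$.

\begin{lem}\label{shape}
For each $\lambda\ne0$ there is a self-adjoint operator $S_\lambda$ on $\Lie A$ such that:
\begin{enumerate}
\item[(a)] at smooth points of $Y\times X$ where $j_\lambda>0$, we have $\|(d\varphi_\lambda|_{Y\times X})^{-1}S_\lambda\|\le2^g/j_\lambda$;
\item[(b)] there is an injection $\xi\mapsto\xi'$ of $\Lambda^\vee$ into itself with $|S_\lambda\xi|\ge|\xi'|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S_0$ be obtained from $(\lambda\lambda^*)^{1/2}$ by replacing each eigenvalue $\sigma_i$ with $\max(\sigma_i,\sigma_b)$. Put $S_\lambda=S_0/\max(1,\sigma_b)$. The operators $S_0^{-1}\lambda$ and $\sigma_bS_0^{-1}$ have norm at most $1$, and $\det S_0=\Delta_\lambda\sigma_b^a$. So the map
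\[
T_yY\oplus T_xX\to\Lie A,\qquad(v,v')\mapsto S_0^{-1}(\sigma_bv'-\lambda v)=S_0^{-1}d\varphi_\lambda(v,\sigma_bv')
\]
has norm at most $2$ and determinant of absolute value $j_\lambda$. Its inverse has norm at most $2^g/j_\lambda$, which gives (a). For (b), take $\xi'=\xi$ if $\sigma_b\ge1$, and $\xi'=\lambda^*\xi$ if $\sigma_b<1$.
\end{proof}

\subsection{Proof of Theorem~\ref{equi} and Corollary~\ref{dense}}

Take distinct endomorphisms $\lambda_k$ and points $t_k\in A$. It suffices to prove the assertions along a subsequence. We replace the index $\lambda_k$ by $k$, and restrict $\varphi_k$ to $Y\times X$. By Theorem~\ref{main} we may assume that $\varphi_k$ is finite. Since $A$ is normal, its fibres have at most $d_k$ points.

We may also assume that the operators $\Delta_k^{-1}\bigwedge^b\lambda_k$ converge. Then $j_k$ converges uniformly to a function $j$, which is not identically zero by Lemma~\ref{jac}. The function $j^2$ is real analytic on the smooth locus of $Y\times X$, which is connected. So $\Omega=\{j>0\}$ is open, dense and of full measure. The $\nu_k$ converge in total variation to the probability measure $\nu$ with density proportional to $j^2$. Its support is $Y\times X$.

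Fix a smooth function $f$ with compact support in $\Omega$, and put
\[
F_k(t)=\frac1{d_k}\sum_{z\in\varphi_k^{-1}(t)}f(z).
\]
For large $k$, the functions $j_k$ are bounded away from $0$ near the support of $f$. So $\varphi_k$ is a local isomorphism there, and $F_k$ is smooth. By Lemma~\ref{shape}(a), the derivative of $F_k$ in the direction $S_kw$ is at most $C|w|$ in absolute value, with $C$ independent of $k$. Let $\rho$ be a smooth probability density on the unit ball of $\Lie A$. For $\ep>0$ we obtain
\begin{equation}\label{smear}
\Bigl|F_k(t_k)-\int F_k(t_k+\ep S_kw)\rho(w)\,dw\Bigr|\le C\ep.
\end{equation}
Expanding $F_k$ in a Fourier series, the integral equals
\[
\sum_{\xi\in\Lambda^\vee}\gamma_k(\xi)\,\chi_\xi(t_k)\,\widehat\rho(\ep S_k\xi),\qquad\text{where }\ \gamma_k(\xi)=\int f(y,x)\,\chi_{\lambda_k^*\xi}(y)\,\overline{\chi_\xi(x)}\,d\nu_k.
\]
The term $\xi=0$ is $\int f\,d\nu_k$. As $\widehat\rho$ decays rapidly, Lemma~\ref{shape}(b) bounds $\sum_\xi|\widehat\rho(\ep S_k\xi)|$ independently of $k$, for fixed $\ep$.

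We claim that $\sup_{\xi\ne0}|\gamma_k(\xi)|\to0$. For $k\ne l$ the endomorphism $\lambda_k-\lambda_l$ is an isogeny. So a given pair of lattice vectors has the form $(\lambda_k^*\xi,-\xi)$, with $\xi\ne0$, for at most one $k$. These pairs therefore tend to infinity with $k$, uniformly in $\xi\ne0$.

It remains to see that the Fourier coefficients of $f\nu$ on $A\times A$ tend to $0$ at infinity. Consider frequencies tending to infinity whose directions converge to a real linear form $\eta\ne0$. The tangent spaces of $Y\times X$ span $\Lie(A\times A)$, by simplicity. So $\eta$ vanishes on the tangent space only along a closed set of measure zero. Remove a neighbourhood of this set of small mass with a smooth cut-off, and integrate by parts on the rest. This proves the claim.

Letting $k\to\infty$ and then $\ep\to0$ in \eqref{smear}, we get $F_k(t_k)\to\int f\,d\nu$. The measures $d_k^{-1}\sum_{z\in\varphi_k^{-1}(t_k)}\delta_z$ have mass at most $1$, and $\nu(\Omega)=1$. They therefore converge weakly to $\nu$ on all of $Y\times X$. This proves Theorem~\ref{equi}.

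In the situation of Corollary~\ref{dense}, there is nothing to prove if $Y=A$. Otherwise choose a subvariety $X'\subset X$ of dimension $g-\dim Y$ which meets the given open set $O$. Apply Theorem~\ref{equi} to $X'$ and $Y$, with a non-zero $f\ge0$ supported in $Y\times(O\cap X')$. All weak limits of the $\nu_\lambda$ have full support, so $\int f\,d\nu_\lambda$ is bounded away from $0$ outside a finite set of $\lambda$. Hence, for all but finitely many $\lambda$, the sum in Theorem~\ref{equi} is positive for every $t$.\qed

\end{document}
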